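\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Addendum}[Theorem]{Addendum}
\newtheorem{Result}[Theorem]{Result}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\N}{\mathbb N}
\newcommand{\M}{\mathcal M}
\newcommand{\Lip}{\operatorname{Lip}}

\begin{document}

\title{Principal fibrations and the growth exponents of homotopy sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ and $Y$ be finite complexes with $Y$ simply connected, and let $g(L)$
count the homotopy classes of $L$-Lipschitz maps $X\to Y$. Gromov conjectured
that $g$ grows like an integer power of $L$. A polynomial upper bound is known,
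as are examples with a logarithmic factor or a fractional exponent.

It is shown here that $\log g(L)/\log L$ need not converge, and that its limit,
when it exists, need not be rational or even computable. The pairs which occur as
its lower and upper limits are exactly those of the bounded computable sequences
of non-negative rational numbers. The targets are built from principal
fibrations whose isotropy groups vary with the solutions of a Diophantine system.

As an application, neither growth nor torsion growth is determined by the
rational homotopy type of $Y$.
\end{abstract}
\maketitle

\section{Results and discussion}

A \emph{finite complex} will mean a finite connected simplicial complex, with the
path metric in which each simplex is standard. Let $X$ and $Y$ be finite complexes
with $Y$ simply connected. For $e\in[X,Y]$, let $\Lip(e)$ be the infimum of the
Lipschitz constants of the maps in $e$. The \emph{growth function} of $[X,Y]$ is
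\[
g(L)=\#\{e\in[X,Y] : \Lip(e)\leqslant L\}.
\]
The \emph{exponents} of a function $\phi\geqslant1$ are the two numbers
\[
\Bigl(\liminf_{L\to\infty}\frac{\log\phi(L)}{\log L},\
\limsup_{L\to\infty}\frac{\log\phi(L)}{\log L}\Bigr).
\]
Homotopy equivalences of finite complexes can be taken to be Lipschitz, so the
exponents of $g$ depend only on the homotopy types of $X$ and $Y$.

Gromov \cite[Chapter 7]{Gromov-book}, \cite{Gromov-QHT} conjectured that $g$ grows
like an integer power of $L$. Manin and Weinberger \cite{MW} proved that $g$ is
bounded by a polynomial, and found a pair with growth $L^8\log L$. Their work and
Manin's \cite{Manin} also give, for each rational number greater than $4$, a pair
with both exponents equal to that number. Two parts of the conjecture survive
these examples: that the two exponents agree, and that their common value is
rational. As far as the author knows, both have remained open. Both are false,
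and the possible exponents can be listed.

Call a pair $(\alpha,\beta)$ \emph{admissible} if some bounded computable sequence
of non-negative rational numbers has lower limit $\alpha$ and upper limit $\beta$.
Let $A$ be the simply connected finite complex of Arkowitz and Lupton, described
in \S\ref{rigid section}.

\begin{Theorem}\label{exponents}
For all $X$ and $Y$ as above, the exponents of $g$ form an admissible pair.
Conversely, every admissible pair is the pair of exponents of the growth function
of $[A,Y]$ for some simply connected finite complex $Y$.
\end{Theorem}

In particular $g(L)=L^{\alpha+o(1)}$ is possible if and only if $\alpha\geqslant0$
is the limit of a computable sequence of rational numbers.

One might hope that $g$ behaves well whenever the count of rational homotopy
classes does. Rationalization $[X,Y]\to[X,Y_{(0)}]$ has finite fibres
\cite[II.5.4]{HMR}. Consider the fibres which contain a class with
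$\Lip\leqslant L$. Let $g_\Q(L)$ be their number and let $t(L)$ be the size of the
largest one. The function $t$ is the \emph{torsion growth} of \cite{MW}.

\begin{Theorem}\label{torsion}
Let $(\alpha,\beta)$ be admissible. For every sufficiently large integer $d$ there
is a simply connected finite complex $Y$ such that, for $[A,Y]$, the exponents of
$g_\Q$ are $(d,d)$, those of $t$ are $(\alpha,\beta)$, and those of $g$ are
$(d+\alpha,d+\beta)$.
\end{Theorem}

Manin and Weinberger show that in some cases torsion growth depends only on the
rational homotopy type of $Y$. This does not hold in general.

\begin{Addendum}\label{not rational}
The complex $Y$ in the second half of Theorem \ref{exponents} can be chosen
rationally equivalent to a simply connected finite complex $Y'$ with $[A,Y']$
finite. The complex in Theorem \ref{torsion} can be chosen rationally equivalent
to one for which $t$ is bounded.
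\end{Addendum}

The homotopy sets are enumerated by the method of Taylor \cite{Taylor}. For a
principal fibration $E\to B$, the classes in $[X,E]$ over $f\in[X,B]$ form the
cokernel of a homomorphism defined on the group of lifts of $f$ to the free loop
space of $B$. This homomorphism changes with $f$. Here the fibration is designed
so that the classes $f$ which lift to $E$ are, up to bounded ambiguity, the
solutions of a given Diophantine system, and so that the order of the cokernel
records one coordinate of the solution.

Let $Q=(Q_1,\dots,Q_J)$ be integral quadratic forms in variables
$c,s_1,\dots,s_r$, and put $S=\{s\in\Z^r : Q(1,s)=0\}$. Call $Q$ \emph{proper} if
$s=0$ is the only integer solution of $Q(0,s)=0$, and $s_1\neq0$ for all $s\in S$.
Write $|s|$ for the Euclidean norm, and $\asymp$ for equality up to factors
bounded away from $0$ and $\infty$.

\begin{Theorem}\label{enumeration}
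Let $Q$ be proper and let $k\geqslant0$ be an integer. There is a simply connected
finite complex $Y$ and a partition $[A,Y]=Z\sqcup\bigsqcup_{s\in S}F_s$ with the
following properties, the implied constants being independent of $s$.
\begin{enumerate}
\item[(a)] Each $F_s$ is a fibre of rationalization, and $\#F_s\asymp|s_1|^k$.
\item[(b)] Each $e\in F_s$ has $\Lip(e)\asymp|s|^{1/8}$.
\item[(c)] If $k=0$ then $Z$ is finite. In general the fibres of rationalization
in $Z$ have bounded size, and $Z$ contains $O(L^{Dk})$ classes with
$\Lip\leqslant L$, where $D$ depends only on $A$.
\end{enumerate}
\end{Theorem}

The required systems are built in \S\ref{integer points}. In Theorem \ref{torsion},
which already refutes both parts of the conjecture, $\alpha$ and $\beta$ come
entirely from the cokernels. To reach small exponents as well, the proof of
Theorem \ref{exponents} takes $k=0$ and lets $s_1$ govern the number of solutions
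instead.

\begin{Remark}
Rutter \cite{Rutter} described the isotropy groups earlier in the case of
H-spaces, and their variation is also the source of the factor $\log L$ in
\cite{MW}. \v Cadek, Kr\v c\'al, Matou\v sek, Vok\v r\'\i nek and Wagner \cite{CKMVW}
encoded quadratic equations in extension problems. There the constant terms come
from a map prescribed on a subcomplex, whereas here they come from the rigidity
of $A$. Building spaces over the Arkowitz--Lupton example in order to inherit its
rigidity is an idea of Costoya and Viruel \cite{CV}.
\end{Remark}

\begin{Remark}
The solution of Hilbert's tenth problem is not enough for the arithmetic step.
Every auxiliary unknown enters into $\Lip$, so it must be polynomially bounded,
and the number of its values must be known. The way around this is to compare the
heights of consecutive multiples of a point on an elliptic curve. Garcia-Fritz,
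Pasten and Vidaux \cite{GPV} used comparisons of heights on an elliptic curve to
interpret arithmetic. Reading the index of a solution of Pell's equation from a
congruence is due to Robinson \cite{Robinson}. The recent preprint
\cite{single-fold} announces Diophantine representations with unique witnesses.
That theorem is not used here, but its proof may well contain a device like
Lemma \ref{logarithm}, and no priority is claimed for that lemma.
\end{Remark}

\section{Recall of some known results}

\subsection{Principal fibrations}
All targets below are simply connected, so based and free homotopy classes agree.
Let $p\colon E\to B$ be the homotopy fibre of $w\colon B\to C$, and write $B^X_*$
for the space of based maps. The group of lifts of $f$ to the free loop space of
$B$ is $\pi_1(B^X_*,f)$.

\begin{Result}[{\cite[\S1, Theorem 1.1]{Taylor}}]\label{isotropy}
The set $p_\#^{-1}(f)\subset[X,E]$ is non-empty exactly when $wf$ is
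null-homotopic, and then $[X,\Omega C]$ acts transitively on it. The isotropy
group of $e\in p_\#^{-1}(f)$ is the image of
\[
\pi_1(B^X_*,f)\longrightarrow\pi_1(C^X_*,wf)\cong[X,\Omega C],
\]
where the isomorphism is conjugation by the null-homotopy of $wf$ given by $e$.
The action is natural for maps of principal fibrations.
\end{Result}

Suppose that $C=\prod K(\pi_i,n_i)$ and that $w$ has components
$w_i\in H^{n_i}(B;\pi_i)$. A loop at $f$ is a map $\Phi\colon X\times S^1\to B$.
If $\iota$ generates $H^1(S^1)$, write
\[
\Phi^*w_i=f^*w_i\times1+\psi_i(\Phi)\times\iota .
\]

\begin{Lemma}\label{slant}
Under a suitable identification $[X,\Omega C]=\prod H^{n_i-1}(X;\pi_i)$, the
homomorphism in Result \ref{isotropy} is $\Phi\mapsto(\psi_i(\Phi))$.
\end{Lemma}
\begin{proof}
The coefficient of $\iota$ is defined for every loop in $C^X_*$ and depends only on
its free homotopy class. Conjugation by a path therefore does not change it. On
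loops at the constant map it is, up to sign, the usual identification.
\end{proof}

\subsection{Lipschitz maps}
In this subsection $X$ and $Y$ are finite complexes and $Y$ is simply connected.
Let $X_j$ be the $j$-th edgewise subdivision of $X$. Its simplices have diameter
$O(1/j)$ and fall into finitely many shapes, independent of $j$.

\begin{Result}[{\cite[\S2]{CDMW}}]\label{approximation}
There is a constant $K$ such that every simplicial map $X_j\to Y$ is
$Kj$-Lipschitz, and every class with $\Lip\leqslant j/K$ contains such a map.
\end{Result}

\begin{Result}[\cite{MW}]\label{polynomial}
The growth function of $[X,Y]$ is bounded by a polynomial.
\end{Result}

\begin{Result}[\cite{FV}]\label{decidable}
There is an algorithm which decides whether two simplicial maps from a finite
complex to $Y$ are homotopic.
\end{Result}

The next result is a special case of Manin's shadowing principle. Suppose $X$ is
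also simply connected. Fix a minimal model $m_X\colon\M_X\to\Omega^*X$, with
values in piecewise smooth forms, and fix generators for the minimal model $\M_Y$.

\begin{Result}[{\cite[Theorem 4-1]{Manin}}]\label{shadow}
There is a constant $K$ with the following property. Let $L\geqslant1$, and let
the rationalization of $e\in[X,Y]$ be represented by $\pi\colon\M_Y\to\M_X$. If
$\|m_X\pi(v)\|_\infty\leqslant L^{\deg v}$ for all generators $v$ of degree at most
$\dim X$, then $\Lip(e)\leqslant KL$.
\end{Result}

\subsection{A rigid space}\label{rigid section}
Arkowitz and Lupton \cite[\S5]{AL} introduced the minimal algebra
$\M=\Lambda(x_1,x_2,y_1,y_2,y_3,z)$ over $\Q$ with generators of degrees
$8$, $10$, $33$, $35$, $37$, $119$ and differential
\[
dx_i=0,\quad dy_1=x_1^3x_2,\quad dy_2=x_1^2x_2^2,\quad dy_3=x_1x_2^3,\quad
dz=x_1^4\omega_1\omega_2+x_1^{15}+x_2^{12}.
\]
Here $\omega_1=x_1y_2-x_2y_1$ and $\omega_2=x_1y_3-x_2y_2$ are cocycles. The
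polynomials $x_1^2x_2^2$ and $x_1^{15}+x_2^{12}$ vanish together only at the
origin, so $H^*(\M)$ is finite dimensional, with top degree $208$
\cite[\S32]{FHT}. Let $A$ be any simply connected finite complex with minimal
model $\M$.

\begin{Result}[\cite{AL}]\label{rigid}
The set $[A,A_{(0)}]$ has two elements, which multiply $x_1$ by $0$ and by $1$.
Hence $[A,A]$ is finite.
\end{Result}
\begin{proof}
An endomorphism of $\M$ multiplies $x_1$ and $x_2$ by scalars $a$ and $b$. Each
$y_i$ spans its degree, so the $y_i$ are multiplied by $a^3b$, $a^2b^2$ and $ab^3$.
An element of degree $119$ is a multiple of $z$ plus a sum $\sum P_iy_i$ with
$P_i\in\Q[x_1,x_2]$, and $d\sum P_iy_i$ is a polynomial divisible by $x_1x_2$.
Comparing the three terms of $dz$ gives $a^9b^5=a^{15}=b^{12}$. The rational
solutions are $a=b=0$ and $a=b=1$.

Two endomorphisms with the same $a$ differ only on $z$, and there by a cocycle.
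They are homotopic if this cocycle is exact. A cocycle of degree $119$ does not
involve $z$ and satisfies $P_1x_1^2+P_2x_1x_2+P_3x_2^2=0$. It therefore lies in
$\Q[x_1,x_2]\omega_1+\Q[x_1,x_2]\omega_2$, and by degree it is a linear combination
of $x_1^7x_2^2\omega_1$, $x_1^2x_2^6\omega_1$, $x_1^3x_2^5\omega_2$ and
$x_1^8x_2\omega_2$. All four are exact because
\[
d(y_1y_2)=x_1^2x_2\omega_1,\quad d(y_2y_3)=x_1x_2^2\omega_2,\quad
d(y_1y_3)=x_1x_2^2\omega_1+x_1^2x_2\omega_2 .
\]
Finally, rationalization has finite fibres.
\end{proof}

Note also that $H^8(A;\Q)$ and $H^{16}(A;\Q)$ have bases $x_1$ and $x_1^2$, and that
$H^i(A;\Z)$ is finite for $i=7,9,15,17$.

\subsection{Arithmetic}

\begin{Result}[{\cite[curve 37A]{Cremona}, \cite[VIII.9.3]{Silverman}}]\label{curve}
The rational points of the elliptic curve $y^2+y=x^3-x$ form an infinite cyclic
group generated by $P=(0,0)$. For $n\neq0$ there are unique integers $a,b,v$ with
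$v\geqslant1$, $\gcd(a,v)=1$ and $nP=(a/v^2,b/v^3)$. If $H_n=a^2+v^4$, then
$\log H_n=\lambda n^2+O(1)$ for a constant $\lambda>0$.
\end{Result}

The points with $x=0$ are $\pm P$. For any other affine point $(x,y)$, the addition
law shows that the first coordinate of $(x,y)+P$ is $-(x+y)/x^2$.

\begin{Result}[{see \cite[\S2]{Davis}}]\label{Pell}
Let $u\geqslant2$. The non-negative integer solutions of $\xi^2-(u^2-1)\eta^2=1$
are given by $\xi_j+\eta_j\sqrt{u^2-1}=(u+\sqrt{u^2-1})^j$, $j\geqslant0$. The
$\eta_j$ increase strictly, $\eta_{j+1}=u\eta_j+\xi_j$, and
$\eta_j\equiv j\pmod{u-1}$. Moreover $\eta_{j+1}=2u\eta_j-\eta_{j-1}$, whence
$(2u-1)^{j-1}\leqslant\eta_j\leqslant(2u)^{j-1}$ for $j\geqslant1$.
\end{Result}

\begin{Result}[Jacobi]\label{squares}
If $M$ is odd and positive, the number of $\mathbf a\in\Z^4$ with
$|\mathbf a|^2=M$ is eight times the sum of the divisors of $M$. In particular it
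lies between $8M$ and $8M(1+\log M)$.
\end{Result}

Write $\exp_\gamma$ and $\log_\gamma$ for the $\gamma$-fold iterates of $\exp$ and
$\log$. A subset of $\N^i$ is \emph{elementary} if membership of $\mathbf a$ can be
decided in time $\exp_\gamma(|\mathbf a|)$ for some fixed $\gamma$.

\begin{Result}\label{bounded MRDP}
For an elementary set $\mathcal R\subset\N^i$ there are an integer polynomial
$\Delta$ and an integer $\gamma$ as follows. A point $\mathbf a\in\N^i$ lies in
$\mathcal R$ if and only if $\Delta(\mathbf a,\mathbf b)=0$ has a solution
$\mathbf b$ in natural numbers, and in that case there is a solution with
$|\mathbf b|\leqslant\exp_\gamma(|\mathbf a|)$.
\end{Result}

This is the standard bounded form of the theorem of Davis, Putnam, Robinson and
Matiyasevich. Gaifman and Dimitracopoulos \cite{GD} prove that theorem in the
theory $I\Delta_0+\exp$, and Parikh's theorem for this theory bounds the witnesses
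by a fixed tower of exponentials; see \cite[I.3 and V.1]{HP}.

\section{The proof of Theorem \ref{enumeration}}\label{enumeration section}

Cohomology is integral unless coefficients are shown. Let $h$ generate $H^8(A)$
modulo torsion, and let $T\geqslant1$ annihilate the torsion in $H^*(A)$. Put
\[
B=A\times K(\Z,8)^r\times K(\Z,9)^k,\qquad C=K(\Z,16)^J\times K(\Z,17)^k .
\]
Let $\tau_1,\dots,\tau_r\in H^8(B)$ and $\sigma_1,\dots,\sigma_k\in H^9(B)$ be the
fundamental classes, and regard $h$ as a class on $B$ as well. Let
$w\colon B\to C$ have components
\[
T\,Q_j(h,\tau_1,\dots,\tau_r)\quad(1\leqslant j\leqslant J),\qquad
T\,\tau_1\sigma_i\quad(1\leqslant i\leqslant k),
\]
and let $p\colon E\to B$ be its homotopy fibre. The space $E$ is simply connected
and of finite type. Let $Y$ be \emph{any} finite complex with a
$(\dim A+2)$-connected map to $E$. Then $[A,Y]=[A,E]$ and
$[A,Y_{(0)}]=[A,E_{(0)}]$.

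\subsection{The classes which lift}
For $f\in[A,B]$ define integers $c$ and $s_i$ by $f^*h\equiv ch$ and
$f^*\tau_i\equiv s_ih$ modulo torsion. Call $(c,s)$ the \emph{type} of $f$, and of
any lift of $f$. Since
\[
[A,B]=[A,A]\times H^8(A)^r\times H^9(A)^k,
\]
Result \ref{rigid} shows that the types are the elements of $\{0,1\}\times\Z^r$,
and that the number of $f$ of any one type is bounded.

The components of $wf$ are the classes $TQ_j(c,s)h^2$ and $k$ zeros, because $T$
removes every torsion term. As $h^2$ has infinite order, $f$ lifts if and only if
$Q(c,s)=0$. Since $Q$ is proper, the types which lift are $(0,0)$ and the $(1,s)$
with $s\in S$. Let $Z$ and $F_s$ be the corresponding subsets of $[A,E]$.

\subsection{The isotropy groups}
Let $f$ be a class of type $(c,s)$ which lifts. The group acting on
$p_\#^{-1}(f)$ is
\[
[A,\Omega C]=H^{15}(A)^J\times H^{16}(A)^k,
\]
and its first factor is finite. For a loop $\Phi$ at $f$ write
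\[
\Phi^*\tau_1=f^*\tau_1\times1+a\times\iota,\qquad
\Phi^*\sigma_i=f^*\sigma_i\times1+b_i\times\iota .
\]
The classes $a\in H^7(A)$ and $f^*\sigma_i\in H^9(A)$ are torsion, and all values
of $(b_i)\in H^8(A)^k$ occur. The coefficient of $\iota$ in
$\Phi^*(T\tau_1\sigma_i)$ is $Ts_1hb_i$. By Lemma \ref{slant}, the projection of
the isotropy group to $H^{16}(A)^k$ is
\begin{equation}\label{image}
(\Z\cdot Ts_1h^2)^k .
\end{equation}
Let $\delta$ be the index of $\Z\cdot Th^2$ in $H^{16}(A)$, which is finite. If
$s_1\neq0$, Result \ref{isotropy} gives
\[
(\delta|s_1|)^k\leqslant\#p_\#^{-1}(f)\leqslant
\bigl(\#H^{15}(A)\bigr)^J(\delta|s_1|)^k .
\]
Hence $\#F_s\asymp|s_1|^k$.

Repeat the calculation for $E_{(0)}\to B_{(0)}$. By Result \ref{rigid}, an element
of $[A,B_{(0)}]$ is determined by its type. The group which acts is
$H^{16}(A;\Q)^k$. The isotropy group is all of it if $s_1\neq0$, and is zero if
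$s_1=0$. So for $s\in S$ there is exactly one rational class of type $(1,s)$. This
proves (a).

\subsection{Lipschitz constants}
Let $e\in F_s$. The integer $s_i$ is obtained by pulling back a fixed $8$-form on
$Y$ and integrating over a fixed cycle in $A$. Therefore $|s|=O(\Lip(e)^8)$.

For the opposite inequality, write $h$ also for the multiple of $x_1$ which
represents it. The minimal model of $E$ is
\[
\M_E=\M\otimes\Lambda(\tau_i,\sigma_i,\zeta_j,\rho_i),\qquad
d\zeta_j=Q_j(h,\tau),\quad d\rho_i=\tau_1\sigma_i,
\]
with $\tau_i$ and $\sigma_i$ closed. The model $\M_Y$ is obtained by adjoining
generators of degree greater than $\dim A+1$. Define $\pi_s\colon\M_E\to\M$ to be
the identity on $\M$, to send $\tau_i$ to $s_ih$, and to send the remaining
generators to $0$. It commutes with $d$ because $Q(1,s)=0$. It extends to $\M_Y$
because $\M$ has no cohomology above $\dim A$.

The extension has type $(1,s)$, so by the uniqueness just proved it represents
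the rationalization of $e$. Result \ref{shadow} applies with $L=O(|s|^{1/8})$.
This proves (b).

\subsection{The classes of type $(0,0)$}
The set $Z$ is a finite union of orbits $p_\#^{-1}(f)$. If $k=0$, the group which
acts is finite, and so is $Z$. In general the rational isotropy group is zero, so
two classes in one orbit with the same rationalization differ by a torsion element
of $[A,\Omega C]$. This bounds the fibres of rationalization in $Z$.

Let $E_1$ be the homotopy fibre of
$T\tau\sigma\colon K(\Z,8)\times K(\Z,9)\to K(\Z,17)$, and fix a finite complex
$Y_1$ with a $(\dim A+2)$-connected map to $E_1$. By Result \ref{polynomial} the
growth function of $[A,Y_1]$ is $O(L^D)$ for some $D$, which depends only on $A$.

The pairs $(\tau_1,\sigma_i)$ give $k$ maps of principal fibrations $E\to E_1$, and
so a function $[A,Y]\to[A,Y_1]^k$. On the $(\dim A)$-skeleton of $Y$ these maps
deform to Lipschitz maps into $Y_1$. By Result \ref{approximation}, the function
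therefore takes classes with $\Lip\leqslant L$ to classes with $\Lip=O(L)$, for
$L\geqslant1$. The calculation of \eqref{image} shows that $H^{16}(A)$ acts freely
on the classes in $[A,E_1]$ which pull $\tau$ back to a torsion class. Hence two
classes in one orbit of $Z$ with the same image differ by an element of the finite
group $H^{15}(A)^J$. The function is thus boundedly finite-to-one on $Z$, and (c)
follows. \qed

\section{Some results on integer points}\label{integer points}

This section is purely arithmetic, and its notation is independent of
\S\ref{enumeration section}. Its aim is the following.

\begin{Proposition}\label{points}
There are positive integers $\mu_0$ and $\nu_0$ with the following property. Let
$(\theta_i)$ be a computable sequence of rational numbers in $[-1,1]$. Let
$\kappa\geqslant0$ and $\mu\geqslant\mu_0$ be integers, and let $\nu$ be a positive
multiple of $\nu_0$. Then there are a proper system $Q$, with $s_1$ odd and
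positive on $S$, and a function $\vartheta(R)$, such that as $R\to\infty$:
\begin{enumerate}
\item[(a)] $\vartheta$ takes values in the convex hull of the $\theta_i$ and has
the same lower and upper limits as $(\theta_i)$;
\item[(b)] there are at most $R^{\max(\mu+\kappa\vartheta(R),0)/\nu+o(1)}$ points
$s\in S$ with $|s|\leqslant R$, and all of them have
$s_1\leqslant R^{\max(\vartheta(R),0)/\nu+o(1)}$;
\item[(c)] if $\vartheta(R)\geqslant0$, at least
$R^{(\mu+\kappa\vartheta(R))/\nu-o(1)}$ of them have
$s_1\geqslant R^{\vartheta(R)/\nu-o(1)}$.
\end{enumerate}
\end{Proposition}

Unknowns range over $\Z$. Polynomial inequalities are allowed at first and are
removed later. The condition $\gcd(a,v)=1$, for $v\geqslant1$, abbreviates
$aa_1+vv_1=1$ and $0\leqslant a_1<v$. A congruence abbreviates an equation with a
new unknown for the quotient. In both cases the new unknowns are uniquely
determined. To \emph{lower the degree} of a system of equations is to introduce
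unknowns for monomials, each defined as a product of two earlier unknowns, until
every equation has degree at most $2$. This does not change the number of
solutions.

\subsection{A system which takes logarithms}
Fix a large integer $u_*$, and let $\mathcal L$ be the system
\begin{gather}
b^2+bv^3=a^3-av^4,\quad a^2\geqslant1,\quad v\geqslant1,\quad\gcd(a,v)=1,
\label{L1}\\
a'a^2+vv'^2(av+b)=0,\quad v'\geqslant1,\quad\gcd(a',v')=1,\label{L2}\\
H=a^2+v^4,\quad uH\leqslant a'^2+v'^4<(u+1)H,\quad u\geqslant u_*,\label{L3}\\
\xi^2-(u^2-1)\eta^2=1,\quad\xi\geqslant0,\quad
0\leqslant\eta\leqslant H<u\eta+\xi,\label{L4}\\
m\equiv\eta\pmod{u-1},\quad0\leqslant m<u-1.\label{L5}
\end{gather}

\begin{Lemma}\label{logarithm}
If $u_*$ is large enough, the solutions of $\mathcal L$ correspond bijectively to
a set of positive integers $n$ which contains all large integers. In the $n$-th
solution $H=H_n$, and the values $u_n$ and $m_n$ of $u$ and $m$ satisfy
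\[
\log u_n=2\lambda n+O(1),\qquad m_n=n/2+O(1).
\]
Moreover $\eta=\eta_m$, and every unknown has absolute value at most $H^2$.
\end{Lemma}
\begin{proof}
By Result \ref{curve}, the solutions of \eqref{L1} are the points $nP$ with
$|n|\geqslant2$. Condition \eqref{L2} says that $a'/v'^2$ is the first coordinate
of $(n+1)P$ in lowest terms. So \eqref{L3} says that $H=H_n$ and
$u=\lfloor H_{n+1}/H_n\rfloor\geqslant u_*$. Now
\[
\log(H_{n+1}/H_n)=2\lambda n+O(1).
\]
Hence $u\geqslant u_*$ holds for all large $n$, and by the choice of $u_*$ it
forces $n$ to be positive and as large as is needed below.

By Result \ref{Pell}, \eqref{L4} has the single solution $(\xi_j,\eta_j)$, where
$\eta_j\leqslant H<\eta_{j+1}$. Thus
\[
(j-1)\log(2u-1)\leqslant\log H<j\log(2u),
\]
which gives $j=n/2+O(1)$. In particular $j<u-1$, so \eqref{L5} says that $m=j$.
Finally, the unknowns in \eqref{L1} and \eqref{L2} are $O(H)$, while
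$u=H^{o(1)}$ and $\xi\leqslant uH$.
\end{proof}

\subsection{A small system}
An unknown bounded by $u_n=H_n^{o(1)}$ has too few values to affect an exponent.
The next lemma fits an arbitrary computation inside this bound.

\begin{Lemma}\label{small}
Let $(\theta_i)$ be as in Proposition \ref{points}. There are a sequence
$(\vartheta_n)$ and a system of equations of degree at most $2$, in $m$ and a
vector $\mathbf z$ of further unknowns, one of which is called $j$, such that:
\begin{enumerate}
\item[(a)] $(\vartheta_n)$ lies in the convex hull of the $\theta_i$ and has the
same lower and upper limits, and $\vartheta_{n'}-\vartheta_n\to0$ uniformly for
$\sqrt n\leqslant n'\leqslant n+1$;
\item[(b)] all solutions with $m=m_n$ have $0\leqslant j\leqslant m_n$ and,
uniformly, $j=(\vartheta_n+o(1))m_n$;
\item[(c)] if $n$ is large and $\vartheta_n\geqslant0$, there is a solution with
$m=m_n$ and $|\mathbf z|^2\leqslant u_n$.
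\end{enumerate}
\end{Lemma}
\begin{proof}
First slow the sequence down. Insert $i$ equally spaced terms between $\theta_i$
and $\theta_{i+1}$, and take a Turing machine which prints the resulting sequence.
Let $\theta'_\ell$ be the last term completed within $\ell$ steps, or the first
term if there is none. Then $(\theta'_\ell)$ lies in the convex hull of the
$\theta_i$ and has the same lower and upper limits. Also
$\theta'_{\ell+1}-\theta'_\ell\to0$, and $\theta'_\ell$ can be computed in time
polynomial in $\ell$.

Apply Result \ref{bounded MRDP} to
\[
\mathcal R=\{(\ell,p,q)\in\N^3 : q\geqslant1,\ \theta'_\ell=p/q\}.
\]
After increasing $\gamma$, for each $\ell$ with $\theta'_\ell\geqslant0$ the
equation $\Delta(\ell,p,q,\mathbf b)=0$ has a solution in natural numbers bounded
by $\exp_\gamma(\ell)$.

By Lemma \ref{logarithm} there is an integer $K$ with $u_{n+1}\leqslant Ku_n$ for
large $n$. Take $\gamma+2$ new copies of $\mathcal L$, and mark the unknowns of the
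$i$-th copy with a superscript $(i)$. Put $m^{(0)}=m$ and impose
\begin{gather}
u^{(i)}\leqslant m^{(i-1)}\leqslant Ku^{(i)}\quad(1\leqslant i\leqslant\gamma+2),
\qquad\ell=m^{(\gamma+2)},\label{descent}\\
p,q,\mathbf b\geqslant0,\qquad\Delta(\ell,p,q,\mathbf b)=0,\qquad
qj\leqslant pm<q(j+1).\label{compute}
\end{gather}

Let $m=m_n$ with $n$ large. Every large integer lies in some interval
$[u_{n'},Ku_{n'}]$, so the copies of $\mathcal L$ and \eqref{descent} can be solved
together. By Lemma \ref{logarithm}, any solution has
$m^{(i)}=(\log m^{(i-1)})/(4\lambda)+O(1)$. Therefore
\begin{equation}\label{ell}
\ell=\frac{\log_{\gamma+2}n}{4\lambda}+O(1).
\end{equation}
The same lemma bounds all the unknowns of the copies by $\exp(O((\log n)^2))$.

Choose one such solution for each large $n$, let $\ell(n)$ be its value of $\ell$,
and put $\vartheta_n=\theta'_{\ell(n)}$. For the remaining $n$ put
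$\vartheta_n=\theta'_0$. By \eqref{ell}, $\ell(n)$ tends to infinity and comes
within a bounded distance of every large integer, and $\ell(n')-\ell(n)$ is bounded
for $\sqrt n\leqslant n'\leqslant n+1$. Since
$\theta'_{\ell+1}-\theta'_\ell\to0$, this proves (a).

Every solution has $\ell=\ell(n)+O(1)$, and \eqref{compute} forces
$0\leqslant\theta'_\ell\leqslant1$ and $j=\lfloor\theta'_\ell m\rfloor$. This proves
(b). If $\vartheta_n\geqslant0$, then \eqref{compute} has a solution with
$\ell=\ell(n)$ and all unknowns at most $n$, because
$\exp_\gamma(\ell(n))\leqslant n$ for large $n$.

Finally, replace each inequality by an equation using four new squares, and lower
the degree. Let $\mathbf z$ be the vector of all unknowns other than $m$. In the
solution just found they are still bounded by $\exp(O((\log n)^2))$, whereas $u_n$
grows exponentially. This proves (c).
\end{proof}

\subsection{Removing inequalities}
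Writing a large number $G\geqslant0$ as a sum of four squares multiplies the number
of solutions by a factor which depends on $G$. A second equation compensates for
this.

\begin{Lemma}\label{inequality}
Let $G$ and $U$ be integers with $G\leqslant U$ and $U\geqslant2$. Consider
\[
|\mathbf a|^2=2G+1,\qquad|\mathbf c|^2+2(2G+1)|\mathbf b|^2=2U+1,
\]
with $\mathbf a,\mathbf c\in\Z^4$ and $\mathbf b\in\Z^2$. If $G<0$ there are no
solutions. If $G\geqslant0$ there are $U^{2+o(1)}$ solutions as $U\to\infty$,
uniformly in $G$.
\end{Lemma}
\begin{proof}
The first assertion is clear. For the second put $M=2G+1\leqslant3U$ and use
Result \ref{squares}. The number of $\mathbf a$ is at least $8M$ and is
$O(M\log U)$. The vector $\mathbf b$ must satisfy $|\mathbf b|^2\leqslant U/M$,
which leaves $O(U/M)$ choices, and each admits $O(U\log U)$ vectors $\mathbf c$.
The number of $\mathbf b$ with $|\mathbf b|^2\leqslant U/(2M)$ is $\asymp U/M$, and
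each of these admits at least $8U$ vectors $\mathbf c$. So the total lies between
constant multiples of $U^2$ and $U^2(\log U)^2$.
\end{proof}

\subsection{The proof of Proposition \ref{points}}
Start with $\mathcal L$, the system of Lemma \ref{small}, and the equation
$W=|\mathbf z|^2$. Add
\begin{equation}\label{power}
\begin{gathered}
W\leqslant u,\qquad\xi'^2-(u^2-1)\eta'^2=1,\qquad\xi'\geqslant0,\qquad
0\leqslant\eta'\leqslant\eta,\\
\eta'\equiv j\pmod{u-1},\qquad s_1=2\eta'+1 .
\end{gathered}
\end{equation}
Here $\eta'=\eta_{j'}$ for some $j'\leqslant m$ congruent to $j$. Since
$0\leqslant j\leqslant m<u-1$, this means that $\eta'=\eta_j$. So a solution is
determined by $n$ and $\mathbf z$. By Result \ref{Pell} and the two lemmas,
\begin{equation}\label{weight}
\log s_1=2\lambda nj+O(n)=(\vartheta_n+o(1))\log H_n .
\end{equation}
For each $n$ there are at most $u_n^{O(1)}=H_n^{o(1)}$ solutions. There is at least
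one if $n$ is large and $\vartheta_n\geqslant0$. The system is now changed in four
steps.

\emph{Step 1.} The only inequalities are those of $\mathcal L$ and \eqref{power}.
Write them as $G_1\geqslant0,\dots,G_I\geqslant0$. These two systems do not depend
on $(\theta_i)$, and on solutions their unknowns are bounded by $H^2$. So there is
an absolute integer $e\geqslant1$ with $G_i\leqslant H^e$ on all solutions. Replace
each inequality by the equations of Lemma \ref{inequality} with $U=H^e$. This
replaces each solution by $H^{2eI+o(1)}$ solutions and creates no others.

Lower the degree of the equations which come from $\mathcal L$ and \eqref{power}.
The other equations already have degree at most $2$. All unknowns are now bounded
by $H^{\nu_0}$ for an absolute integer $\nu_0\geqslant2$. Add unknowns for the
successive powers of $H$ up to $V=H^{\nu_0}$, and put $\mu_0=2eI+4\nu_0$.

\emph{Step 2.} Add $\kappa$ equations $|\mathbf d|^2=s_1$ and $\mu-\mu_0$ equations
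$|\mathbf d|^2=2H+1$, each with its own $\mathbf d\in\Z^4$. By Result \ref{squares},
each solution is replaced by $s_1^\kappa H^{\mu-\mu_0+o(1)}$ solutions. Let
$\mathbf t$ be the vector of all unknowns so far, and let $r_1$ be its length. Then
$V^2\leqslant|\mathbf t|^2\leqslant r_1V^2$.

\emph{Step 3.} Add unknowns $x_1,y_1\in\Z$ and $\mathbf f,\mathbf f'\in\Z^4$ with
\begin{equation}\label{infinity}
x_1^2-2y_1^2=1,\qquad2|\mathbf t|^2+|\mathbf f|^2=x_1^2,\qquad
x_1^2+|\mathbf f'|^2=288\,r_1V^2 .
\end{equation}
The positive values $1,3,17,99,\dots$ of $x_1$ allowed by the first equation are
odd, and their successive ratios lie between $3$ and $6$. The other two equations
force $|x_1|\asymp V$, which leaves boundedly many pairs $(x_1,y_1)$. There is a
value with $4r_1V^2\leqslant x_1^2\leqslant144r_1V^2$, and for it the required
values of $|\mathbf f|^2$ and $|\mathbf f'|^2$ are odd and $\asymp V^2$. By
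Result \ref{squares}, each solution is replaced by $V^{4+o(1)}$ solutions.

\emph{Step 4.} Put $N=\nu/\nu_0$. For $1<i\leqslant N$ add unknowns $x_i,y_i$ with
\[
x_i=x_1x_{i-1}+2y_1y_{i-1},\qquad y_i=x_1y_{i-1}+y_1x_{i-1},\qquad
x_i^2-2y_i^2=1 .
\]
These say that $x_i+y_i\sqrt2=(x_1+y_1\sqrt2)^i$. The number of solutions does not
change, and $|x_N|\asymp V^N=H^\nu$.

Let $s$ be the vector of all unknowns, with $s_1$ first. Every equation has degree
at most $2$. Make each one a quadratic form by means of a new variable $c$, and
call the result $Q$. If $c=0$ then $x_i^2=2y_i^2$, so all $x_i$ and $y_i$ vanish.
The second equation of \eqref{infinity} gives $\mathbf t=0$ and $\mathbf f=0$. Then
$V=0$, and the third gives $\mathbf f'=0$. If $c=1$ then $s_1$ is odd and positive.
So $Q$ is proper.

The set $S$ is the disjoint union of finite sets $S_n$, one for each solution of
$\mathcal L$. Multiplying the factors from the four steps and using \eqref{weight}
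gives
\begin{equation}\label{count}
\#S_n\leqslant H_n^{\mu+\kappa\vartheta_n+o(1)},\quad
\text{with equality if $n$ is large and $\vartheta_n\geqslant0$.}
\end{equation}
There is a constant $K'$ with
$\bigl|\log|s|-\nu\lambda n^2\bigr|\leqslant K'$ for all $s\in S_n$.

For large $R$ let $n$ be the largest integer with
$\nu\lambda n^2+K'\leqslant\log R$, and define $\vartheta(R)=\vartheta_n$. Part (a)
follows from Lemma \ref{small}(a). Also $H_n=R^{1/\nu+o(1)}$, and
\[
S_n\subset\{s\in S:|s|\leqslant R\}\subset\bigcup_{n'\leqslant n+1}S_{n'} .
\]
The first inclusion, with \eqref{weight} and \eqref{count}, proves (c). For (b),
the points with $n'<\sqrt n$ have $|s|\leqslant\exp(O(n))=R^{o(1)}$, so there are
$R^{o(1)}$ of them. For the remaining $n'$, Lemma \ref{small}(a) gives
$\vartheta_{n'}=\vartheta_n+o(1)$, and \eqref{weight} and \eqref{count} give the
stated bounds. \qed

\section{The proofs of Theorems \ref{exponents} and \ref{torsion}}

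Multiplying a polynomially bounded function, or its argument, by a constant does
not change its exponents. This will be used without comment.

\subsection{The exponents are admissible}
Let $G(j)$ be the number of homotopy classes represented by simplicial maps
$X_j\to Y$. By Result \ref{decidable}, $G$ is computable. By
Result \ref{approximation},
\[
g(j/K)\leqslant G(j)\leqslant g(Kj).
\]
For $j\geqslant2$ compute a non-negative rational number within $1/j$ of
$\log G(j)/\log j$. This sequence is bounded by Result \ref{polynomial}. Since $g$
is non-decreasing, its lower and upper limits are the exponents of $g$. This is
the first half of Theorem \ref{exponents}.

For the rest of the section fix an admissible pair $(\alpha,\beta)$, a computable
sequence $(r_i)$ of non-negative rational numbers which exhibits it, and an integer
$M\geqslant1$ with $r_i\leqslant M$ for all $i$.

\subsection{The proof of Theorem \ref{torsion}}
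Put $k=M\nu_0$ and let $d\geqslant\max(\mu_0,Dk)$. Apply Proposition \ref{points}
with
\[
\theta_i=r_i/M,\qquad\kappa=0,\qquad\mu=d\nu_0,\qquad\nu=8\nu_0,
\]
and let $Y$ be given by Theorem \ref{enumeration}. The function
$r(L)=M\vartheta(L^8)$ is non-negative, with lower limit $\alpha$ and upper limit
$\beta$. By the proposition, $L^{d+o(1)}$ points of $S$ satisfy $|s|\leqslant L^8$.
All of them have $s_1^k\leqslant L^{r(L)+o(1)}$, and $L^{d-o(1)}$ of them have
$s_1^k\geqslant L^{r(L)-o(1)}$. Taking maxima and sums over these points gives
\[
\max s_1^k=L^{r(L)+o(1)},\qquad\sum s_1^k=L^{d+r(L)+o(1)} .
\]
By Theorem \ref{enumeration}(a) and (b), the number of points, the maximum and the
sum are the contributions of the sets $F_s$ to $g_\Q$, $t$ and $g$, up to constants
in value and argument. By part (c), $Z$ contributes $O(1)$ to $t$ and $O(L^d)$ to
$g_\Q$ and $g$. \qed

\subsection{Every admissible pair occurs}
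If $\beta=0$, take $Y$ to be a point. Otherwise put $\varepsilon=\alpha$ if
$\alpha>0$, and $\varepsilon=\beta$ if $\alpha=0$. Let $\mu=\mu_0$, choose a
multiple $\nu$ of $\nu_0$ with $8\mu/\nu<\varepsilon$, and put
\[
\kappa=\mu+M\nu,\qquad\theta_i=\frac{\nu r_i/8-\mu}{\kappa}\in[-1,1].
\]
Apply Proposition \ref{points}, and then Theorem \ref{enumeration} with $k=0$. The
function $r(L)=8(\mu+\kappa\vartheta(L^8))/\nu$ has lower limit $\alpha$ and upper
limit $\beta$. The exponents of $g$ are those of
\[
\phi(L)=1+\#\{s\in S:|s|\leqslant L^8\}.
\]
By the proposition, $\phi(L)\leqslant L^{r(L)+o(1)}$, with equality whenever
$r(L)\geqslant8\mu/\nu$.

If $\alpha>0$, equality holds for all large $L$, and the exponents are
$(\alpha,\beta)$. If $\alpha=0$, the inequality shows that the lower exponent is
$0$ and that the upper one is at most $\beta$. Equality holds eventually along any
sequence with $r(L)\to\beta$, so the upper exponent is $\beta$. This completes the
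proof of Theorem \ref{exponents}. \qed

\subsection{The proof of Addendum \ref{not rational}}
There is nothing to prove if $Y$ is a point. Otherwise let $Q$ be the system used
above and put $Q'(c,s)=Q(c,2s)$. Since $s_1$ is odd on $S$, the equation
$Q'(1,s)=0$ has no integer solutions, and $Q'$ is proper. Let $E'$ and $Y'$ be the
spaces built from $Q'$ in \S\ref{enumeration section}, with the same $k$. By
Theorem \ref{enumeration}(c), $[A,Y']$ has bounded torsion growth, and it is finite
if $k=0$.

Doubling on the factors $K(\Z,8)$ of $B$ and on the factors $K(\Z,17)$ of $C$
induces a rational equivalence $E'\to E$. Regard $Y'\to E$ as an inclusion. Then
$H_i(E,Y')$ is finite for $i\leqslant\dim A+2$. It remains to enlarge $Y'$, without
changing its rational type, until the pair is $(\dim A+2)$-connected. The result
may then be used as $Y$.

Suppose $(E,Y')$ is $(i-1)$-connected, with $2\leqslant i\leqslant\dim A+2$. Attach
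$i$-cells along generators of the finite group $\pi_i(E,Y')=H_i(E,Y')$, to obtain
$Y''$. The kernel of $H_i(Y'',Y')\to H_i(E,Y')$ is free of full rank. Lift a basis
of it to $H_{i+1}(E,Y'')=\pi_{i+1}(E,Y'')$ and attach $(i+1)$-cells along the lifts.
The new complex has finite homology relative to $Y'$, and its map to $E$ is
$i$-connected. Now continue by induction on $i$. \qed

\section{Some examples}

\subsection{Pell's equation}
The form $s_1^2-2s_2^2-c^2$ is a proper system. For $k=0$, Theorem
\ref{enumeration} gives a complex with $g(L)\asymp\log L$. For $k=1$ the same
solutions give $t(L)\asymp L^8$, because the cokernel over $s$ has order comparable
to $|s_1|$. The rationally equivalent form $4s_1^2-8s_2^2-c^2$ has no integer
solutions with $c=1$. It gives a finite homotopy set for $k=0$ and bounded torsion
growth for $k=1$.

\subsection{Exponents}

\begin{Example}
There are complexes $Y$ for which $[A,Y]$ has growth $L^{\sqrt2+o(1)}$, or
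$L^{\pi+o(1)}$. If $\mathcal H\subset\N$ is the halting set, then
$\sum_{i\in\mathcal H}2^{-i}$ is the limit of a computable sequence. So this
non-computable number is also a growth exponent.
\end{Example}

\begin{Example}
The sequence $0,100,0,100,\dots$ gives a complex for which, given any
$\varepsilon>0$, each of the inequalities $g(L)<L^\varepsilon$ and
$g(L)>L^{100-\varepsilon}$ holds for arbitrarily large $L$.
\end{Example}

\subsection{Closed manifolds}
The examples can be taken to be closed simply connected Riemannian manifolds.
Crowley and L\"oh \cite{CL} show that $\M$ is the minimal model of such a manifold,
which may be used as $A$. For the target, embed $Y$ in a Euclidean space of large
dimension and take the boundary of a smooth regular neighbourhood. Its map to $Y$
is as highly connected as desired, so \S\ref{enumeration section} applies to it.

\begin{Remark}
The construction depends on the scarcity of self-maps of $A$, which confines $c$
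to the values $0$ and $1$. It says nothing about targets with many self-maps. For
example, if $X$ is a $4$-complex, the enumeration of $[X,S^2]$ in
\cite[\S6.3]{Taylor} leads to homogeneous equations. Whether the growth of $[X,S^2]$
always has a rational exponent is not decided here.
\end{Remark}

\end{document}
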